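\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ua}{u_{\mathrm{app}}}

\title{Global stability for nonlinear wave equations driven by many incoherent sources}
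\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasilinear wave equations in $3+1$ dimensions which satisfy the classical null condition and are driven by independent Gaussian sources of unit size, filling a spacetime region of diameter $R\gg1$. We prove that, if the force has amplitude at most $R^{-1-\delta}$ for some $\delta>0$, then with overwhelming probability the solution is global and stays close to the linear one. The radiated energy can be as large as $R^{2-2\delta}$. The exponent is sharp: at amplitude $CR^{-1}$ we exhibit blowup with probability tending to one. Coherent forces can cause blowup already at amplitude $CR^{-2}$. The theorem applies to every quadratic null system with scalar principal part, and so to all such scalar equations and semilinear systems.

The proof rests on a pointwise inequality for null forms in spacetime frequency, which controls the Picard iterates of every order, and on a new top order energy estimate for oscillating metrics, valid for times almost as long as the inverse square of their amplitude. As a corollary, we obtain global solutions of the unforced equation from data of unit wavelength which lie in a ball of radius $3R$ and have energy almost $R^2$.
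\end{abstract}

\tableofcontents

\section{Introduction}

Physical wave fields are seldom produced by one isolated source. A gravitational wave background, or the vibration of an elastic body under many small impacts, is a superposition of pulses emitted independently at different places and times. Each pulse may be very weak while the total energy is enormous. For equations satisfying the null condition, it is classical that a single weak pulse disperses. How much radiation can be superposed before nonlinear effects take over?

Anderson and Pasqualotto \cite{AP} began the study of such superpositions, as a model for the interaction of gravitational waves with distinct origins. They considered a fixed number of pulses which are moved far apart. In this paper the sources fill a large region, and their number grows with its size. For incoherent sources, we find the exact power law at which global stability ends.

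\subsection{Formulation of the problem and historical remarks}

\subsubsection{Rough description of the results}

Let $m$ be the Minkowski metric and $\Box=-\p_t^2+\Delta$. We consider, for $\phi:\R^{1+3}\to\R^M$, the system
\begin{equation}\label{eq:main}
\Box\phi^A+\sum_B F_B(d\phi^B,d^2\phi^A)=\sum_{B,C}G^A_{BC}(d\phi^B,d\phi^C)+f^A,\qquad \phi=0\ \text{ for }t\le -R .
\end{equation}
The $F_B$ and $G^A_{BC}$ are trilinear and bilinear forms with real constant coefficients. They satisfy the null condition
\begin{equation}\label{eq:null}
F_B(p,p,p)=0,\qquad G^A_{BC}(p,p)=0\qquad\text{whenever }m(p,p)=0 .
\end{equation}
The force is a superposition of translates of a pulse $k\in C_c^\infty(\R^4;\R^{M\times d})$:
\begin{equation}\label{eq:force}
f(X)=\sigma\int_{\R^4}\chi(Y/R)\,k(X-Y)\,dW(Y),\qquad X=(t,x).
\end{equation}
Here $W$ is an $\R^d$-valued white noise, and $\chi\in C_c^\infty(\{|X|<1\})$ is a real envelope. Thus $f$ is smooth, has typical size $\sigma$, and takes independent values at points more than a fixed distance apart. One may replace the integral by a finite sum of pulses with independent amplitudes (Corollary~\ref{cor:pulses}). The linear wave generated by $f$ has amplitude about $\sigma R^{1/2}$ and energy about $\sigma^2R^4$.

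\begin{theorem}[Rough version of Theorems~\ref{thm:main} and~\ref{thm:blow}]
Let $\delta>0$ and $\sigma\le R^{-1-\delta}$. Outside an event whose probability decays faster than every power of $R$, the solution of \eqref{eq:main} is global, decays, and is close to the linear solution. The exponent $-1$ cannot be improved: there is a scalar equation of the form \eqref{eq:main} whose solution, for $\sigma=CR^{-1}$, blows up with probability tending to one.
\end{theorem}

\subsubsection{Localized and multi-localized data}

Quadratic nonlinearities can make small solutions blow up in three dimensions \cite{John}. Klainerman \cite{Kl} and Christodoulou \cite{Ch} proved that \eqref{eq:null} excludes this for small data concentrated near one point. Their hypotheses have been weakened many times, see for instance \cite{PS,HY}. Recently Zhang and Zhou \cite{ZZ} replaced the spatial weights by a little more than two angular derivatives. Large energy is allowed for short pulse and related outgoing data \cite{Yang,MPY}, which are smooth in the angular variables. All these results single out a center.

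The theorem of \cite{AP} allows $N$ centers. The smallness required there is independent of the scale $R$ of the configuration, but it depends on $N$ and on the shape of the configuration. The same paper produces solutions of arbitrarily large energy by fixing $N$ and then taking $R$ large, with no explicit relation between the two.

\subsubsection{Random data}

Since the work of Bourgain \cite{Bo} and Burq--Tzvetkov \cite{BT}, it has been known that random data often behave much better than the worst data of the same size. For wave equations with quadratic derivative nonlinearities, Chanillo, Czubak, Mendelson, Nahmod and Staffilani \cite{CCMNS} bounded the individual Picard iterates. Bringmann \cite{Br} proved local existence slightly below the deterministic threshold. For semilinear Schr\"odinger equations, Deng, Nahmod and Yue \cite{DNY} identified a probabilistic scaling, and proved local existence in the whole subcritical range. Our threshold is the analogue of that scaling for \eqref{eq:main}.

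The closest quasilinear work is that of Deng, Ionescu and Pusateri \cite{DIP1,DIP2}, who obtain long finite lifespans for random water waves of large energy. We borrow their division of labor: an expansion which may lose derivatives is paired with a deterministic estimate which does not. We know of no earlier global existence theorem for quasilinear wave equations with large random data or forcing.

\subsubsection{Why the classical theory does not apply}

Take $\sigma=R^{-1-\delta}$. The solution oscillates at unit wavelength, in every direction, throughout a region of size $R$. Each Lorentz vector field therefore costs a factor $R$, wherever its center is placed. For such waves, the smallness condition of \cite{ZZ} asks for energy below $R^{-2}$, whereas ours is almost $R^2$.

Nor is the amplitude small enough for Gronwall's inequality. It stays near $R^{-1/2-\delta}$ for a time $R$, so the usual energy estimate loses a factor $\exp(R^{1/2-\delta})$. The null condition does not improve this pointwise, since waves cross at angles of order one.

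\subsubsection{A special case: the Nirenberg example}

Consider $\Box\phi=m(d\phi,d\phi)+f$. The function $y=e^{-\phi}$ solves $\p_t^2y-\Delta y=fy$, and $\phi$ exists as long as $y>0$. If $f=-\sigma$ on a ball of radius $R$, then $y$ oscillates with period $2\pi\sigma^{-1/2}$. This gives blowup once $\sigma\ge CR^{-2}$. If $f$ is given by \eqref{eq:force}, its first order effect averages out. The second order effect is a potential of size $\sigma^2$, which becomes visible when $\sigma\sim R^{-1}$. Section~\ref{sec:blow} makes this rigorous for suitable pulses. The main theorem says that no other mechanism acts earlier, even for quasilinear equations.

\subsubsection{A class of large data}

The force vanishes for $t\ge R$. The state of the solution at that time is therefore Cauchy data for the unforced equation.

\begin{theorem}[Rough version of Corollary~\ref{cor:large}]
For every $0<\delta<1$ and all large $R$, the unforced equation has future global solutions whose data are supported in a ball of radius $3R$, oscillate at unit wavelength, and have energy comparable to $R^{2-2\delta}$.
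\end{theorem}

No outgoing condition or angular regularity is imposed on these data.

\subsubsection{Scope of the results}

Our sources are dense and have random amplitudes, so the theorem does not contain the deterministic one in \cite{AP}. They are also spread out in time, and we do not treat Gaussian data prescribed on a single slice. For symmetric systems whose principal part is not scalar, we reach $\sigma\le R^{-3/2-\delta}$, which corresponds to energy $R^{1-2\delta}$ (Remark~\ref{rmk:systems}). Sharpness is proved by one example, and is not claimed for each equation and pulse.

\subsection{Structure of the paper}

Section~\ref{sec:ideas} explains the ideas. Section~\ref{sec:setup} fixes notation and reduces the problem to a finite time interval. Section~\ref{sec:statements} contains the precise statements, and derives the main theorem from two auxiliary ones. Section~\ref{sec:geom} collects two geometric lemmas. The probabilistic estimates are in Section~\ref{sec:iterates}, and the top order estimate is in Section~\ref{sec:top}. They are combined in Section~\ref{sec:nonlinear}. Section~\ref{sec:rest} proves the corollaries and the blowup theorem. The appendix contains a commutator lemma.

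\section{Motivation of the proof and overview of the main ideas}\label{sec:ideas}

Christodoulou's conformal inversion \cite{Ch}, taken at scale $R$, turns the global problem into a problem on a time interval of length $R$. The new coefficients vary on scale $R$, and the new force is again of the type \eqref{eq:force}. There is no dispersion left to exploit. We must instead show that waves of amplitude $a$ persist for a time almost $a^{-2}$.

\subsection{The iterates}

Let $\dd(p)$ be the modulus of the symbol of $\Box$, regularized at scale $1/R$. Every null form satisfies
\[
|Q(p,q)|\lesssim R\,\big(\dd(p)\,\dd(q)\,\dd(p+q)\big)^{1/2}.
\]
This is a pointwise relative of the symbol bounds behind the bilinear estimates of Klainerman and Machedon \cite{KM}. In a Picard iterate, each internal propagator $\dd^{-1}$ is cancelled by the two vertices it joins. Hence the $n$-th iterate gains $(\sigma R)^n$, and no counting of diagrams is needed. The same bound reveals some structure: the approximate solution is a \emph{Gaussian} field, plus a remainder smaller than $1/R$.

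Following an idea familiar from wave turbulence \cite{CG}, we build an approximate solution of very high order and prove that it is linearly stable. The inequality above gives this stability with a loss of derivatives.

\subsection{The top order estimate}

The main difficulty is to recover the lost derivatives. The normal form which removes a null form is singular, like the inverse of the angle between the two waves. Moreover, the metric bends high frequency rays, and this could destroy the cancellation on which the normal form relies.

We use no normal form for this part. We first show that the integral of a null form along \emph{straight} rays is $O(a)$, however long the rays are. We then compare with the true rays on intervals of length $\ell\le R^{1/2}$. The change in direction of a ray is itself the integral of a null form, so it should be $O(a)$. The ray then moves by only $O(a\ell)\ll1$, and the integral along it changes by $O(a^2\ell)$. Bisecting the interval closes this circle of estimates, as in the construction of the Young integral \cite{Young}.

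The argument must work at all frequencies, including those at which geometric optics is inaccurate. We therefore measure the displacement of rays by commutators of the propagator with phase space translations. Lemma~\ref{lem:comm} converts these into the estimate we need.

\section{Setup}\label{sec:setup}

\subsection{Notation}

Throughout, $0<\delta<1$ is fixed, $R$ is large, $\sigma\le R^{-1-\delta}$ except in the blowup theorem, and
\[
\kappa=R^{-\delta}.
\]
Constants in $\lesssim$ do not depend on $R$. The symbol $\lessapprox$ also allows a fixed power of $\log R$. An event has \emph{overwhelming probability} (w.o.p.) if its probability is at least $1-C_KR^{-K}$ for every $K$. We write $D=-i\nabla_x$ and $\Lambda=|D|$. The length $|X|$ is Euclidean.

For a spacetime frequency $p=(\tau,\xi)$, put $p^2=m(p,p)$ and
\[
\rho(p)=|p|+R^{-1},\qquad w(p)=\big||\tau|-|\xi|\big|+R^{-1},\qquad \dd(p)=\rho(p)w(p).
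\]
The operator $\Box_R=e^{-t/R}\Box\, e^{t/R}$ has symbol $(\tau-i/R)^2-|\xi|^2$, whose modulus is comparable to $\dd(p)$. Its inverse $\Box_R^{-1}$ is the Fourier multiplier with the reciprocal symbol. This is the conjugate of the retarded solution operator, so it is causal. Its norm on $H^s(\R^4)$ is $O(R^2)$.

\subsection{Classical null forms}

Bilinear null forms are combinations of $m(p,q)$ and the antisymmetric forms $Q_{\alpha\beta}(p,q)=p_\alpha q_\beta-p_\beta q_\alpha$. We abbreviate $Q(du,dv)$ to $Q(u,v)$. A trilinear null form, which we take symmetric in its last two slots, can be written as
\begin{equation}\label{eq:tri}
F(du,d^2v)=l(du)\,\Box v+\sum_\gamma Q^\gamma(u,\p_\gamma v),
\end{equation}
with $l$ linear and $Q^\gamma$ antisymmetric, both depending linearly on $F$. Indeed, $F(p,p,p)=l(p)p^2$ for some $l$. The form $F'(p,q,q')=F(p,q,q')-l(p)m(q,q')$ vanishes on the diagonal. Polarization gives $F'(p,q,q)+2F'(q,p,q)=0$, and so $3F'(p,q,q)=2F'(p,q,q)-2F'(q,p,q)$.

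\subsection{Gaussian tools}

Let $I_j$ denote the $j$-fold Wiener integral. We suppress the vector indices of the noise, and use three standard facts.

\begin{itemize}
\item[(G1)] We have $\E|I_j(\mathsf k)|^2\le j!\|\mathsf k\|_{L^2}^2$. For symmetric kernels, $I_j(\mathsf k)I_{j'}(\mathsf k')$ is a linear combination of the integrals $I_{j+j'-2l}$ of their contractions in $l$ variables, $0\le l\le\min(j,j')$ \cite[Section 1.1]{Nu}.

\item[(G2)] All moments of a Hilbert space valued polynomial $Y$ in $W$ of bounded degree are comparable \cite[Section 1.4]{Nu}. Hence $\|Y\|\le R^\eps(\E\|Y\|^2)^{1/2}$ w.o.p., for each $\eps>0$. By Sobolev embedding on unit cubes, variance bounds for a polynomial field and its derivatives give supremum bounds on a ball of radius $CR$, with the same loss.

\item[(G3)] Let $B=\sum\gamma_iB_i$, where the $\gamma_i$ are independent standard Gaussians and $\sum\|B_i\|_{HS}^2<\infty$. Suppose that $\sum B_i^*B_i$ and $\sum B_iB_i^*$ have norm at most $\varsigma^2$. The noncommutative Khintchine inequality \cite{LPP} gives, for every integer $n\ge1$,
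\[
\E\|B\|^{2n}\le C_n\max\Big(\operatorname{tr}\big(\textstyle\sum B_i^*B_i\big)^n,\operatorname{tr}\big(\sum B_iB_i^*\big)^n\Big)\le C_n\varsigma^{2n-2}\,\E\|B\|_{HS}^2 .
\]
\end{itemize}

\subsection{The conformal inversion}

In the next definition, $c$ stands for $c(X/R)$, with $c$ in a bounded set of real functions in $C_c^\infty(\R^4)$.

\begin{definition}\label{def:adm}
A bilinear operator $\cN$ is \emph{admissible} if each component $\cN^A(u,v)$ is a finite sum of terms of the following types:
\begin{itemize}
\item[(a)] $c\,Q(u^B,\p_\alpha v^A)$ with $Q$ antisymmetric, $\ c\,\p_\alpha u^B\,\Box v^A$, and $R^{-1}c\,u^B\p_\alpha\p_\beta v^A$, where the list of these terms is the same for every $A$;
\item[(b)] $c\,Q(u^B,v^C)$ with $Q$ a null form;
\item[(c)] $R^{-1}c\,\p^\alpha u^B\p^\beta v^C$ with $\max(|\alpha|,|\beta|)=1$, and $R^{-2}c\,u^Bv^C$.
\end{itemize}
A force is \emph{admissible} if it is supported in $\{|X|\le R/2\}$ and equals $\sigma\int k_R(Y/R,X-Y)\,dW(Y)$, with $k_R$ in a bounded subset of $C_c^\infty(\R^8)$.
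\end{definition}

If $\cN$ is admissible, then so is $\cN_R(u,v)=e^{-t/R}\cN(e^{t/R}u,e^{t/R}v)$.

Let $\tilde X=X+(10R,0)$. Where $\tilde X$ is future timelike, define
\[
X'=\frac{R^2\tilde X}{m(\tilde X,\tilde X)},\qquad y=X'/R,\qquad \Omega=\frac{R^2}{|m(\tilde X,\tilde X)|}=-m(y,y).
\]
The cone $\mathcal C=\{|x|\le t+2R\}$ contains the support of $f$. It is mapped onto the bounded set $\{|x'|-R/8\le t'<-|x'|\}$. On $\mathcal C$ we have
\begin{equation}\label{eq:Omega}
\Omega\sim\frac{R^2}{(R+|t|+|x|)(R+|t-|x||)} .
\end{equation}

\begin{lemma}\label{lem:conf}
Write $\phi(X)=\Omega\,u(X')$. On $\mathcal C$, equation \eqref{eq:main} is equivalent to
\[
\Box u=\cN(u,u)+\Omega^{-3}f,
\]
where $\cN$ is admissible. If $f$ is given by \eqref{eq:force}, then $\Omega^{-3}f$ is an admissible force in the variable $X'$.
\end{lemma}

\begin{proof}
We follow \cite{Ch}. We have $\Box\phi=\Omega^3\Box u$ and $\p_\alpha(\Omega u)=\Omega\,\Gamma_\alpha u$, where
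\begin{equation}\label{eq:Gamma}
\Gamma_\alpha=m(y,y)\,\p'_\alpha-2y_\alpha\big(y^\beta\p'_\beta+R^{-1}\big).
\end{equation}
The new nonlinearity is thus $\Omega^{-1}\big(G(\Gamma u,\Gamma v)-F(\Gamma u,\Gamma\Gamma v)\big)$, evaluated at $v=u$. Modulo $m(y,y)$, the operator $\Gamma_\alpha$ is a multiple of $y_\alpha$, and $\Gamma_\beta\Gamma_\gamma$ is a multiple of $y_\beta y_\gamma$. By \eqref{eq:null}, the polynomial coefficients of the numerator vanish on the null cone. They are therefore divisible by $\Omega$.

Where $\Omega\ne0$, the principal part of $\Gamma$ is a conformal linear map. So the terms with the most derivatives are null forms at those points, and by continuity at all points. In the other terms, each missing derivative is replaced by a factor $R^{-1}$. We apply \eqref{eq:tri}, and cut off the coefficients outside $|y|\le1/4$. This gives an admissible $\cN$.

Finally, a change of variables carries white noise to white noise times the square root of the Jacobian. The inversion is a fixed smooth map in the variables $X/R$, so it carries $k(X-Y)$ to a kernel of the required form.
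\end{proof}

From now on we drop the primes.

\section{Precise statement of the main theorems}\label{sec:statements}

\subsection{Main theorem}

Let $\phi_{\mathrm{lin}}$ be the retarded solution of $\Box\phi_{\mathrm{lin}}=f$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:null}. Fix $k$, $\chi$, $0<\delta<1$ and $n\ge1$. Let $f$ be given by \eqref{eq:force}, with $\sigma\le R^{-1-\delta}$. There are an integer $N$, independent of $R$, and an event of overwhelming probability on which the following holds.

Let $f_*$ be any smooth function supported in $\{|X|\le R\}$ with $\|f_*\|_{C^N}\le R^{-100}$. Then \eqref{eq:main}, with force $f+f_*$, has a unique global smooth solution. It is supported in $\mathcal C$, and for $1\le|\alpha|\le n$ it satisfies
\begin{equation}\label{eq:decay}
|\p^\alpha\phi|+R^{\delta}\,|\p^\alpha(\phi-\phi_{\mathrm{lin}})|\le R^{-\frac12-\frac\delta2}\,\frac{R^2}{(R+|t|+|x|)(R+|t-|x||)} .
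\end{equation}
\end{theorem}

\begin{corollary}[Finitely many pulses]\label{cor:pulses}
Fix $\eta>0$ and let $h\le R^{-\eta}$. Let $\gamma_Y$, $Y\in h\mathbb Z^4$, be independent standard Gaussian vectors. Then w.o.p.\ equation \eqref{eq:main} with the force
\[
f_h(X)=\sigma h^2\sum_{Y\in h\mathbb Z^4}\chi(Y/R)\,k(X-Y)\,\gamma_Y,\qquad\sigma\le R^{-1-\delta},
\]
has a global smooth solution, and $\p^\alpha\phi$ obeys the bound in \eqref{eq:decay}.
\end{corollary}

\subsection{Statement of the auxiliary theorems}

Let $\cN$ and $f$ be admissible. Define the iterates as the retarded solutions of
\[
\Box u_1=f,\qquad \Box u_n=\sum_{i+j=n}\cN(u_i,u_j).
\]
Let $g_n$ be the component of $u_n$ in the first Wiener chaos.

\begin{theorem}[The iterates]\label{thm:iter}
Fix $n$, $\alpha$, $C$ and $\eps>0$. Then w.o.p., on the ball $|X|\le CR$,
\begin{align*}
|\p^\alpha g_n|&\le\kappa^nR^{-\frac12+\eps},\\
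|\p^\alpha\Box g_n|+|\p^\alpha\p(u_n-g_n)|+R^{-1}|u_n-g_n|&\le\kappa^nR^{-1+\eps}.
\end{align*}
\end{theorem}

Put $|u|_n=\sup_{t\le0}\big(R^{-1}|u|+\sum_{1\le|\alpha|\le n}|\p^\alpha u|\big)$.

\begin{theorem}[The nonlinear problem on a slab]\label{thm:slab}
For every $n$ there is an $N$ such that w.o.p.\ the following holds. Let $f_*$ be smooth and supported in $\{|X|\le R/2\}$, with $\|f_*\|_{C^N}\le R^{-90}$. Then the problem
\[
\Box u=\cN(u,u)+f+f_*,\qquad u=0\ \text{ for }t\le-R,
\]
has a smooth solution on $\{t\le0\}$, and $|u_1|_n+R^\delta|u-u_1|_n\lesssim R^{-\frac12-\frac{3\delta}4}$.
\end{theorem}

\subsection{Proof of the main theorem given the auxiliary theorems}

Apply Theorem~\ref{thm:slab} to the equation produced by Lemma~\ref{lem:conf}. By finite speed of propagation, $u$ vanishes outside the future of the point $(-R/8,0)$. So $\phi=\Omega u$ vanishes outside $\mathcal C$. Extended by zero, it is a global smooth solution. The function $u_1$ corresponds to $\phi_{\mathrm{lin}}$. By \eqref{eq:Gamma}, $|\p^\alpha(\Omega u)|\lesssim\Omega|u|_n$ on $\mathcal C$ for $1\le|\alpha|\le n$. Together with \eqref{eq:Omega}, this gives \eqref{eq:decay} for large $R$. Since $\p\phi$ is small, uniqueness follows from the local theory \cite[Section 6.4]{Ho}. \qed

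\subsection{Large data, and sharpness}

\begin{corollary}\label{cor:large}
Suppose that $\chi\not\equiv0$ and that $\hat k$ does not vanish identically on the null cone. Let $\sigma=R^{-1-\delta}$ and $f_*=0$. There is a constant $c>0$ such that w.o.p.
\[
\|\p\phi(R,\cdot)\|_{L^2}^2=(c+o(1))R^{2-2\delta}.
\]
The data of $\phi$ at time $R$ are supported in $\{|x|\le3R\}$, and they generate a future global solution of the unforced equation.
\end{corollary}

\begin{theorem}\label{thm:blow}
There are $k$ and $\chi$ with the following property. Let $\sigma_0$ be any sufficiently large constant, and let $\sigma=\sigma_0/R$. Then the probability that
\[
\Box\phi=m(d\phi,d\phi)+f,\qquad\phi=0\ \text{ for }t\le-R,
\]
has a smooth solution on $\{t\le R/5\}$ tends to zero as $R\to\infty$.
\end{theorem}

\section{Geometry of interacting waves}\label{sec:geom}

\subsection{Null forms in spacetime frequency}

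\begin{lemma}\label{lem:symbol}
Let $Q$ be a bilinear null form, and let $r=p+q$. Then
\begin{gather}
\dd(r)\lesssim R^2\dd(p)\dd(q)\lesssim\jb{Rq}^2\,\dd(p),\label{eq:slow}\\
|Q(p,q)|+\dd(p)+\dd(q)\lesssim R\big(\dd(p)\dd(q)\dd(r)\big)^{1/2}.\label{eq:key}
\end{gather}
If $q$ is null and $|q|\ge1$, then also
\begin{equation}\label{eq:onshell}
|Q(p,q)|^2\lesssim|q|^2\jb p\,\rho(p)\,\big(w(p)+w(r)\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\dd\ge\rho/R\ge R^{-2}$ and $|p^2|\lesssim\dd(p)\lesssim|p^2|+\rho(p)/R$. Hence
\[
\dd(r)\lesssim\dd(p)+\dd(q)+\rho(p)\rho(q)\lesssim R^2\dd(p)\dd(q),
\]
which gives \eqref{eq:slow}. Since $\dd$ is even, the same inequality holds after permuting $p,q,r$. So each of $\dd(p),\dd(q),\dd(r)$ is bounded by the right side of \eqref{eq:key}. So is $2m(p,q)=r^2-p^2-q^2$.

The antisymmetric forms are the components of $\mathbf E=\tau_p\xi_q-\tau_q\xi_p$ and $\mathbf H=\xi_p\times\xi_q$. Expanding, we find
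\[
|\mathbf E|^2=\tau_p\tau_r\,q^2+\tau_q\tau_r\,p^2-\tau_p\tau_q\,r^2,\qquad
|\mathbf H|^2=|\mathbf E|^2+p^2q^2-m(p,q)^2 .
\]
Using $|\tau|\le R\,\dd$ and $1\le R^2\dd(r)$, we obtain \eqref{eq:key}.

If $q^2=0$, the same identities give $|\mathbf H|^2\le|\mathbf E|^2\lesssim|q||r|\dd(p)+|p||q|\dd(r)$. Also $m(p,q)^2\lesssim|p||q|(\dd(p)+\dd(r))$. Since $\rho(p)+\rho(r)\lesssim|q|\jb p$, this proves \eqref{eq:onshell}.
\end{proof}

\subsection{The intersection of two cones}

The next lemma uses the distances to two points as coordinates. This is the change of variables of \cite[Section 5.2]{AP}, applied here in frequency space.

\begin{lemma}\label{lem:cones}
Uniformly in $c=(\tau_c,\xi_c)$,
\begin{equation}\label{eq:cones}
\int\frac{\jb p^{-10}\,dp}{\dd(p)\,\dd(c-p)}\lessapprox\frac1{|\xi_c|},\qquad
\int\frac{\jb p^{-10}\,dp}{|\xi|^j\,w(p+c)}\lessapprox1\quad(j=0,1,2).
\end{equation}
\end{lemma}

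\begin{proof}
For the second bound, integrate in $\tau$ first. For the first, let $r_1=|\xi|$ and $r_2=|\xi_c-\xi|$. After integration in the remaining angle, $d\xi=2\pi r_1r_2|\xi_c|^{-1}dr_1dr_2$. The variable $r_2$ ranges over an interval of length at most $2r_1$. Since $\dd\ge|\xi|w$, the integral is bounded by a constant times
\[
\frac1{|\xi_c|}\iiint\frac{\jb\tau^{-5}\jb{r_1}^{-5}\,dr_2\,dr_1\,d\tau}{(|r_1-|\tau||+R^{-1})(|r_2-|\tau_c-\tau||+R^{-1})}\lesssim\frac{\log^2R}{|\xi_c|}.\qedhere
\]
\end{proof}

\section{Main estimates on the iterates}\label{sec:iterates}

\subsection{An algebra of random fields}

Put
\[
\ee_s(p)=R^4\jb{Rp}^{-s},\qquad\theta_s(p)=\dd(p)^{-1/2}\jb p^{-s}.
\]
For large $s$ we have $\int\ee_s\lesssim1$, $\ \ee_s*\ee_s\lesssim\ee_s$, and, by \eqref{eq:cones}, $\int\theta_s^2\lessapprox1$. For a kernel $\mathsf k(X;Y_1,\dots,Y_j)$, let
\[
\hat{\mathsf k}(r;p_1,\dots,p_j)=\int e^{-ir\cdot X+i\sum p_l\cdot Y_l}\,\mathsf k\,dX\,dY,\qquad\bar p=p_1+\dots+p_j .
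\]

\begin{definition}\label{def:size}
A random field $U(X)=\sum_jI_j(\mathsf k_j(X;\cdot))$, with finitely many Schwartz kernels, has \emph{size $\mathsf A$ and center $q$} if, for every $s$,
\[
|\hat{\mathsf k}_j(r;p_1,\dots,p_j)|\lessapprox_s\mathsf A\,\dd(r)^{-1/2}\,\ee_s(r-q-\bar p)\prod_{l=1}^j\theta_s(p_l).
\]
The constants must not depend on $q$. If no center is mentioned, it is $0$.
\end{definition}

By \eqref{eq:slow}, the factor $\ee_s$ allows us to interchange $\dd(r)$ and $\dd(q+\bar p)$. Consequently, the size of a field with center $0$ is preserved by differentiation, and by multiplication with $c(X/R)$ for $c\in C_c^\infty$.

\begin{lemma}\label{lem:alg}
Let $U$ have size $\mathsf A$, and let $U'$ have size $\mathsf A'$ and center $q$. Then $\Box_R^{-1}\cN_R(U,U')$ and $\Box_R^{-1}\cN_R(U',U)$ have size $R\mathsf A\mathsf A'\jb q$ and center $q$. The same holds for the plane wave $U'=e^{iq\cdot X}$, with $\mathsf A'=\jb q$.
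\end{lemma}

\begin{proof}
Write $\widehat{\cN_R(u,v)}(r)=\iint\mathsf v(r;r',r'')\hat u(r')\hat v(r'')\,dr'dr''$. We apply \eqref{eq:key} and \eqref{eq:slow} to each term in Definition~\ref{def:adm}, using $\rho/R\le\dd$ for the terms with a factor $R^{-1}$. This gives
\[
|\mathsf v(r;r',r'')|\lesssim_sR\,\ee_s(r-r'-r'')\big(\jb{r'}+\jb{r''}\big)\big(\dd(r)\dd(r')\dd(r'')\big)^{1/2}.
\]
By (G1), the transformed kernels of $\cN_R(U,U')$ are combinations of
\[
\int\mathsf v(r;r',r'')\,\hat{\mathsf k}(r';p',\eta)\,\hat{\mathsf k}'(r'';p'',-\eta)\,dr'\,dr''\,d\eta,\qquad\eta=(\eta_1,\dots,\eta_l).
\]
The powers of $\dd(r')$ and $\dd(r'')$ cancel. After lowering $s$, the factor $\jb{r'}+\jb{r''}$ costs only $\jb q$. The three factors $\ee_s$ convolve to $\ee_s(r-q-\bar p'-\bar p'')$, in which $\eta$ does not appear. Each $\eta_i$ then contributes $\int\theta_s^2\lessapprox1$. Finally, $\Box_R^{-1}$ turns $\dd(r)^{1/2}$ into $\dd(r)^{-1/2}$. The resulting bound is symmetric in the $p$ variables, so symmetrization is harmless.

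For the plane wave, the integral in $r''$ is replaced by evaluation at $q$, and $\dd(q)^{1/2}\lesssim\jb q$.
\end{proof}

The transformed kernel of $e^{-t/R}f$ is $O(\sigma\,\ee_s(r-p)\jb p^{-s})$. Hence $e^{-t/R}u_1$ has size $\kappa/R$. By induction,
\begin{equation}\label{eq:sizes}
e^{-t/R}u_n\ \text{ has size }\ \kappa^n/R .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:iter}}

Let $U_j$ be the component of degree $j$ of a field of size $\mathsf A$. We invert the Fourier transform in $r$, and use (G1) and Plancherel's theorem. For any $X$ and $\alpha$, and any $s$, this gives
\[
\E\big|\p^\alpha\p U_j(X)\big|^2+R^{-2}\,\E|U_j(X)|^2\lessapprox\mathsf A^2\int\frac{\rho(\bar p)}{w(\bar p)}\prod_{l=1}^j\theta_s(p_l)^2\,dp .
\]
For $j=0$ the right side is $\mathsf A^2$. For $j\ge2$, absorb $\rho(\bar p)$ by lowering $s$. The first bound in \eqref{eq:cones} gives $(\theta_s^2*\theta_s^2)(c)\lessapprox|\xi_c|^{-1}\jb c^{-10}$. By the second, the integral over $p_1$ and $p_2$ is $\lessapprox1$, uniformly in the other variables. So the right side is again $\lessapprox\mathsf A^2$.

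For $j=1$, the same computation gives
\[
\E|\p^\alpha U_1(X)|^2\lessapprox\mathsf A^2\int\frac{\jb p^{-10}}{\dd(p)^2}\,dp\lessapprox\mathsf A^2R,\qquad\E|\p^\alpha\Box_RU_1(X)|^2\lessapprox\mathsf A^2 .
\]
The theorem now follows from \eqref{eq:sizes} and (G2). \qed

\subsection{Linear stability with a loss of derivatives}

Fix $N_0$. Put $\ua=u_1+\dots+u_{N_0}$ and $g=g_1+\dots+g_{N_0}$, and define
\[
\cK v=\Box_R^{-1}\big(\cN_R(e^{-t/R}\ua,v)+\cN_R(v,e^{-t/R}\ua)\big).
\]

\begin{proposition}\label{prop:dyson}
For each fixed $i\ge0$, w.o.p.\ $\|\cK^i\|_{H^{i+5}(\R^4)\to H^1(\R^4)}\le R^4\kappa^i$.
\end{proposition}

\begin{proof}
Let $i\ge1$. By Lemma~\ref{lem:alg}, $\cK^ie^{iq\cdot X}$ has size $\kappa^i\jb q^{i+1}$ and center $q$. Since $\dd^{-1}\le R^2$ and $\int\ee_s^2\lesssim R^4$, we get
\[
\E\|\cK^ie^{iq\cdot X}\|_{H^1}^2\lessapprox R^6\kappa^{2i}\jb q^{2i+4}.
\]
Multiply by $\jb q^{-2i-10}$ and integrate in $q$. This shows that the Hilbert--Schmidt norm of $\cK^i:H^{i+5}\to H^1$ has second moment $\lessapprox R^6\kappa^{2i}$. Now apply (G2).
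\end{proof}

\subsection{Cancellation along free waves}

From now on,
\[
a=R^{-\frac12-\frac\delta2},\qquad \ell_0=R^{\frac12},\qquad L=R^{\frac\delta8}.
\]
Let $\Pi$ be a smooth radial spatial multiplier which vanishes for $|\xi|\le1$ and equals $1$ for $|\xi|\ge2$. Let $P_{\le L}$ be a smooth cutoff to $|\xi|\le L$, equal to $1$ for $|\xi|\le L/2$. Put $\mathsf n_\pm(\xi)=(1,\pm\xi/|\xi|)$.

For a function $\psi$, a null form $Q$, two signs, and an interval $I\subset[-R,0]$, define an operator on $L^2(\R^3)$ by
\[
B_I^{\pm,\pm'}=\int_Ie^{\mp'it\Lambda}\,\Pi\,Q\big(\p\psi(t),\mathsf n_\pm(D)\big)\,\Pi\,e^{\pm it\Lambda}\,dt .
\]
In $Q(\p\psi,\mathsf n_\pm(D))$, the multiplier acts first.

\begin{definition}
A real function $\psi$ is \emph{oscillatory} if the following hold for $t\in[-R,0]$.
\begin{itemize}
\item[(O1)] Its spatial Fourier transform is supported in $|\eta|\le L$. For $1\le|\alpha|\le20$, we have $|\p^\alpha\psi|\le a$ and $\|\widehat{\p^\alpha\psi}(t)\|_{L^1}\le R^2$.
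\item[(O2)] For every $I$, and for $Q=m$ and $Q=Q_{\alpha\beta}$,
\[
\|B_I^{\pm,\pm}\|\le a,\qquad\|\jb DB_I^{\pm,\mp}\|+\|B_I^{\pm,\mp}\jb D\|\le a .
\]
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:osc}
Let $\psi$ be a fixed derivative of $P_{\le L}\big(c(X/R)\p^\alpha g^A\big)$, where $c$ is as in Definition~\ref{def:adm}. Then w.o.p.\ $\psi$ is oscillatory.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:iter} gives (O1), with $R^{-\frac12-\delta+\eps}$ in place of $a$. For the $L^1$ bound we use $\|\hat\psi\|_{L^1}\lesssim\|\psi\|_{H^2}$. It remains to prove (O2).

\smallskip
{\bf Step 1: the square functions.} The field $\psi$ lies in the first chaos and has size $\kappa/R$. By Young's inequality, for any function $\Phi$ and any $s$,
\begin{equation}\label{eq:var}
\E\Big|\int\hat\psi\,\Phi\,dp\Big|^2\lessapprox\frac{\kappa^2}{R^2}\int\frac{|\Phi(p)|^2}{\dd(p)^2}\jb p^{-s}\,dp .
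\end{equation}
Write $B=B_I^{\pm,\pm'}$, $p=(\tau,\eta)$ and $\zeta=\xi+\eta$. Then $\widehat{BV}(\zeta)=\int\hat\psi(p)\,\mathsf m(p,\xi)\hat V(\xi)\,dp$. The multiplier $\mathsf m$ is supported where $|\xi|,|\zeta|\ge1$, and
\[
|\mathsf m|\lesssim\frac{|Q(p,q)|}{|\xi|\,\Theta},\qquad q=(\pm|\xi|,\xi),\qquad\Theta=\big|\tau\pm|\xi|\mp'|\zeta|\big|+R^{-1}.
\]
With $q'=(\pm'|\zeta|,\zeta)$, we have $\Theta\ge w(p+q)$ and $\Theta\ge w(p-q')$. By \eqref{eq:onshell},
\[
\frac{|\mathsf m|^2}{\dd(p)^2}\lesssim\frac{\jb p}{\dd(p)\Theta}\Big(\frac1\Theta+\frac1{w(p)}\Big)\lesssim\frac{R\jb p}{\dd(p)\Theta}.
\]
For $c=q$ and $c=-q'$, we have $w(p+c)^{-1}\lesssim|\xi_c|\jb p\,\dd(p+c)^{-1}$. So Lemma~\ref{lem:cones} gives
\begin{equation}\label{eq:schur}
\int\frac{|\mathsf m|^2}{\dd(p)^2}\jb p^{-s}\,dp\lessapprox R,
\end{equation}
both when $\xi$ is held fixed and when $\zeta$ is held fixed.

If the two signs are opposite, then $|\xi|+|\zeta|\le\Theta+|\tau|$. Hence $(|\xi|+|\zeta|)|\mathsf m|\lesssim|p|+|p||\mathsf m|$. So in this case \eqref{eq:schur} also holds with the weights $\jb\xi$ and $\jb\zeta$.

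Let $B$ now denote any of the operators in (O2), and expand $B=\sum\gamma_iB_i$ in an orthonormal basis for the noise. We apply \eqref{eq:var} to $\widehat{BV}(\zeta)$ and to $\widehat{B^*V}(\xi)$, and use \eqref{eq:schur}. This gives
\begin{equation}\label{eq:square}
\Big\|\sum B_i^*B_i\Big\|+\Big\|\sum B_iB_i^*\Big\|\lessapprox\kappa^2/R .
\end{equation}

\smallskip
{\bf Step 2: polynomially bounded frequencies.} Tile frequency space by cubes $\mathsf C$ of side $R$, with centers $\xi_0\in R\mathbb Z^3$. The operator $B$ shifts frequencies by at most $L$. So $\|B\|\lesssim\sup_{\mathsf C}\|B1_{\mathsf C}(D)\|$.

Suppose that $|\xi_0|\le2R^{10}$. Then $\E\|B1_{\mathsf C}(D)\|_{HS}^2\le R^{C}$, with $C$ absolute. By \eqref{eq:square} and (G3) with $n$ large, w.o.p.
\begin{equation}\label{eq:cube}
\|B1_{\mathsf C}(D)\|\le R^{-\frac12-\delta+\eps}.
\end{equation}
There are polynomially many such cubes. By (O1), these operators are Lipschitz in the endpoints of $I$, with constant at most $R^{11}$. A union bound over a net therefore gives \eqref{eq:cube} for all these cubes and all $I$ at once.

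\smallskip
{\bf Step 3: higher frequencies.} Let $|\xi_0|\ge R^{10}/2$ and $\omega_0=\xi_0/|\xi_0|$. Write $B$ as an integral in $(t,\eta)$ of $\widehat{\p\psi}(t,\eta)e^{i\eta\cdot x}$ times a multiplier.

If the signs agree, the multiplier on $\mathsf C$ is a component of
\[
\mathsf n_\pm(\xi)\,e^{\pm it(|\xi|-|\xi+\eta|)}=\mathsf n_\pm(\omega_0)\,e^{\mp it\omega_0\cdot\eta}+O(R^{-7}).
\]
Conjugate by $e^{i\xi_0\cdot x}$ and use (O1). It follows that $\|B1_{\mathsf C}(D)\|$ changes by $O(R^{-4})$ if $\xi_0$ is replaced by a lattice point nearest to $R^{10}\omega_0$. That point was treated in Step 2.

If the signs are opposite, the phase is $\pm t(|\xi|+|\xi+\eta|)$. Integrate by parts twice in $t$. Up to $O(R^{-4})$, the weighted operator equals a constant times the boundary values of $e^{\pm it\Lambda}Q(\p\psi,\mathsf n_\pm)e^{\pm it\Lambda}1_{\mathsf C}(D)$. Their norm is $O(\sup|\p\psi|)$.

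Thus \eqref{eq:cube} holds for every cube, up to a constant. Taking $\eps<\delta/2$ gives (O2).
\end{proof}

\section{The top order energy estimate}\label{sec:top}

This section is deterministic. For $v:\R^{1+3}\to\mathbb C^M$, put
\[
V=(V_+,V_-),\qquad V_\pm=\p_tv\pm i\Lambda v .
\]
Then $\|V\|_{L^2}^2=2\|\p v\|_{L^2}^2$ and $\p v=\frac12\sum_\pm\mathsf n_\pm(D)V_\pm$. Let $\Sigma=\operatorname{diag}(1,-1)$ and $\mathsf n=\operatorname{diag}(\mathsf n_+,\mathsf n_-)$.

A \emph{null term} is an operator
\[
S(t)=h_1(D)\,\mathsf E\,\Pi\,Q(\p\psi(t),\mathsf n(D))\,\Pi\,h_2(D).
\]
Here $\psi$ is oscillatory, $\mathsf E$ is a fixed $2M\times2M$ matrix, and $h_1,h_2$ are fixed scalar symbols of order zero. A function is \emph{small} if its derivatives of order at most $20$ are $O(a/\ell_0)$. A \emph{small term} has the same form as a null term, with $Q(\p\psi,\mathsf n(D))$ replaced by a small function.

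We consider the equation
\begin{equation}\label{eq:model}
\p_t^2v-\Delta v=\Pi(P_1+P_2)\Pi v+(\mathcal SV)_++\mathcal F .
\end{equation}
The operator $\mathcal S$ is a finite sum of null and small terms. The operators $P_1$ and $P_2$ are scalar.
\begin{itemize}
\item $P_1$ is a finite sum of operators $Q(\psi,\p_\gamma\,\cdot\,)$, with $Q$ real and antisymmetric and $\psi$ oscillatory, in which $\p_t^2$ has been replaced by $\Delta$.
\item $P_2$ is a sum of operators $c\,\p_j\p_\alpha$, $1\le j\le3$, with $c$ real and small.
\end{itemize}

\begin{proposition}\label{prop:top}
Suppose that the first derivatives of all the functions $\psi$ above are also oscillatory. If $v$ solves \eqref{eq:model} on $[t_0,t_1]\subset[-R,0]$, then
\[
\sup_{[t_0,t_1]}\|\p v(t)\|_{L^2}\lesssim\|\p v(t_0)\|_{L^2}+\int_{t_0}^{t_1}\|\mathcal F(t)\|_{L^2}\,dt .
\]
\end{proposition}

\begin{proof}
By Duhamel's formula we may take $\mathcal F=0$. Let $T=i\Sigma\Lambda$ and $\cD=(T,\p_1,\p_2,\p_3)$. The equation becomes
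\begin{equation}\label{eq:first}
\p_tV=(T+\cA(t))V,\qquad\cA=\sum_\gamma S_\gamma\cD_\gamma+S',
\end{equation}
where $S_\gamma$ and $S'$ are sums of null and small terms. Let $\cU(t,s)$ be the propagator, and let $\cU_0(t,s)=e^{(t-s)T}$. We fix an interval of length at most $\ell_0$, and all times below lie in it. We shall prove that
\begin{equation}\label{eq:goal}
\|\cU(t,s)\|\le1+Ca,\qquad s\le t .
\end{equation}
This suffices, because $aR/\ell_0\le1$.

\smallskip
{\bf Step 0: preliminary bounds.} The operator $\cA$ maps $H^1\to L^2$ and $L^2\to H^{-1}$ with norm $O(a)$. Equation \eqref{eq:first} differs from the wave equation of a metric $m+O(a)$ by an operator of norm $O(a)$ on $L^2$. The same is true after conjugation by $\jb D^{\pm1}$. Since $a\ell_0=R^{-\delta/2}$, the usual energy estimate shows that $\cU$ is uniformly bounded on $H^{-1}$, $L^2$ and $H^1$, in both time directions.

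For a null term $S$ and $I=[s,t]$, put
\[
\mathcal B_I=\int_I\cU(s,t')S(t')\cU(t',s)\,dt',\qquad B_I=\int_I\cU_0(s,t')S(t')\cU_0(t',s)\,dt' .
\]
By (O2), $\|B_I\|\lesssim a$. Only finitely many null terms will appear in Steps 1 and 2. Define
\[
\mu=\sup\|\mathcal B_I\|,\qquad\nu=\sup_{\gamma,\ s\le t}\big\|[\cD_\gamma,\cU(t,s)]\big\|_{H^1\to L^2},
\]
where the first supremum runs over those terms and over all $I$. Both quantities are finite.

\smallskip
{\bf Step 1: the energy identity.} We show that
\begin{equation}\label{eq:step1}
e:=\sup_{s\le t}\|\cU(t,s)^*\cU(t,s)-1\|\lesssim a+\mu .
\end{equation}
Multiply \eqref{eq:model} by $\p_t\bar v$, and put $\varphi=\Pi v$. After the usual integration by parts, $P_2$ and the small terms change the energy by $O(a)\|V\|^2$.

For $P_1$ we may treat the real and imaginary parts of $\varphi$ separately. The vector field $Z=Q(\psi,\cdot)$ is divergence free, because $Q$ is antisymmetric. It satisfies
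\begin{multline*}
2(Z\p_\gamma\varphi)\p_t\varphi=Z(\p_\gamma\varphi\,\p_t\varphi)+\p_\gamma(Z\varphi\,\p_t\varphi)-\p_t(Z\varphi\,\p_\gamma\varphi)\\
-Q(\p_\gamma\psi,\varphi)\p_t\varphi+Q(\p_t\psi,\varphi)\p_\gamma\varphi .
\end{multline*}
Replacing $\p_t^2$ by $\Delta$ adds a term $z\Box\varphi$, where $z$ is a combination of first derivatives of $\psi$. For this term,
\[
2z\,\Box\varphi\,\p_t\varphi=2\p^\alpha(z\p_\alpha\varphi\,\p_t\varphi)-\p_t\big(z\,m(d\varphi,d\varphi)\big)-m(dz,d\varphi)\p_t\varphi+Q_{0\alpha}(z,\varphi)\p^\alpha\varphi .
\]
The divergences give boundary terms of size $O(a)\|V\|^2$. Every other term is a null form in a derivative of $\psi$ and in $\varphi$, multiplied by $\p\varphi$. Hence there is a sum $S^\sharp$ of null terms with
\[
\|V(t)\|^2-\|V(s)\|^2=\operatorname{Re}\int_s^t\jb{S^\sharp V,V}\,dt'+O(a)\|V(s)\|^2 .
\]
We write $\cU^*S^\sharp\cU=(\cU^*\cU)\,\cU^{-1}S^\sharp\cU$. This gives $e\lesssim a+\mu+a\ell_0e$, and \eqref{eq:step1} follows.

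\smallskip
{\bf Step 2: commutation with derivatives.} We show that
\begin{equation}\label{eq:step2}
\nu\lesssim a+\mu .
\end{equation}
Differentiating the equation gives
\begin{align*}
[\p_j,\cU(t,s)]&=\int_s^t\cU(t,t')\,\p_j\cA(t')\,\cU(t',s)\,dt',\\
(T+\cA(t))\cU(t,s)-\cU(t,s)(T+\cA(s))&=\int_s^t\cU(t,t')\,\p_t\cA(t')\,\cU(t',s)\,dt' .
\end{align*}
Each derivative of $\cA$ has the form \eqref{eq:first}. In the integrals, write $\cD_\gamma\cU=\cU\cD_\gamma+[\cD_\gamma,\cU]$. The null terms then contribute $O(\mu)$, the small terms $O(a)$, and the commutators $O(a\ell_0\nu)$. The last contribution can be absorbed, which proves \eqref{eq:step2}.

\smallskip
It remains to show that $\mu\lesssim a$. We split the matrix $\mathsf E$ of a null term into blocks with respect to $\Sigma$, and treat the off-diagonal and the diagonal blocks separately.

\smallskip
{\bf Step 3: off-diagonal terms.} Let $K(t')=B_{[t',t]}$, so that $\p_{t'}K=-S+[T,K]$. Differentiating $\cU(s,t')K(t')\cU(t',s)$, we obtain
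\[
\mathcal B_I=B_I+\int_s^t\cU(s,t')[K(t'),\cA(t')]\,\cU(t',s)\,dt' .
\]
By (O2), $K$ gains one derivative on either side, with norm $O(a)$. So $\|[K,\cA]\|\lesssim a^2$, and $\|\mathcal B_I\|\lesssim a+a^2\ell_0\lesssim a$.

\smallskip
{\bf Step 4: a commutator estimate for diagonal terms.} Let $S$ be supported in one diagonal block. Let $1\le\ell\le\ell_0$ and $0\le t-s\le\ell$, and put $\cW=\cU_0(s,t)\cU(t,s)$. Let $B$ be either the operator $\cU_0(s,t')S(t')\cU_0(t',s)$ for some $t'\in[s,s+2\ell]$, or its integral over a subinterval of $[s,s+2\ell]$. In both cases $\|B\|\lesssim a$. We claim that
\begin{equation}\label{eq:claim}
\|[\cW,B]\|\lesssim a\,(a+\nu)\,\ell\,L^2\log R .
\end{equation}

Let $\Pi_\lambda$ be the sharp dyadic frequency projections, with $\Pi_1$ projecting on $|\xi|<2$. The operator $B$ shifts frequencies by at most $L$. So $[\cW,B]$ is bounded on $H^{\pm1}$, and $\|\Pi_{\lambda'}[\cW,B]\Pi_\lambda\|\lesssim\min(\lambda/\lambda',\lambda'/\lambda)$. By Schur's test, it suffices to prove
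\begin{equation}\label{eq:block}
\|[\cW,B]\Pi_\lambda\|\lesssim a(a+\nu)\ell L^2\qquad\text{for each }\lambda .
\end{equation}
Duhamel's formula gives
\begin{equation}\label{eq:Wm1}
\|\cW-1\|_{H^1\to L^2}\lesssim a\ell .
\end{equation}
This proves \eqref{eq:block} for $\lambda<100L$. From now on let $\lambda\ge100L$.

We choose three smooth radial cutoffs.
\begin{itemize}
\item $\chi_1=1$ on $[\lambda/2,4\lambda]$, and is supported in $[\lambda/3,6\lambda]$.
\item $\chi_2=1$ on $[\lambda/4,8\lambda]$, and is supported in $[\lambda/5,10\lambda]$.
\item $\chi_3=1$ on $[\lambda/10,20\lambda]$, and is supported in $[\lambda/20,40\lambda]$.
\end{itemize}
Let $\tilde\Pi$ be the projection on $\lambda/10\le|\xi|\le20\lambda$, and write $\|Y\|_\lambda=\|Y\tilde\Pi\|$.

\smallskip
\emph{(i) Translations and multipliers.} By the definition of $\nu$,
\begin{equation}\label{eq:transl}
\|[\cU,e^{iy\cdot D}]\|_\lambda\lesssim|y|\lambda\nu .
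\end{equation}
Let $h$ be bounded, with $|\nabla^jh|\lesssim\lambda^{-j}$ on the support of $\chi_3$. We apply Fourier inversion to $h\chi_3$ and to $\chi_3$, and note that $[\cU,h(1-\chi_3)]\tilde\Pi=-h[\cU,\chi_3]\tilde\Pi$. This gives $\|[\cU,h(D)]\|_\lambda\lesssim\nu$. Since $\Sigma\chi_3=\chi_3(i\Lambda)^{-1}T$, the same argument gives $\|[\cU,\Sigma]\|_\lambda\lesssim\nu$. These bounds also hold for $\cW$.

\smallskip
\emph{(ii) Matrices.} The matrix $\mathsf E$ is $\frac12(1\pm\Sigma)$ times a matrix acting on $\mathbb C^M$. The latter commutes with $T$, $P_1$ and $P_2$, so its commutator with $\cA$ has norm $O(a)$. Hence
\[
\|[\cW,\mathsf E]\|_\lambda\lesssim\nu+a\ell .
\]
This is the only place where we use, beyond hyperbolicity and Step 1, that the principal part is scalar.

\smallskip
\emph{(iii) Modulations.} Let $|\eta|\le L$, and write $Y_\eta=e^{-i\eta\cdot x}Ye^{i\eta\cdot x}$. Then $\|\cA_\eta-\cA\|\lesssim aL$, and $T_\eta=T+J$ with $J=i\Sigma(|D+\eta|-|D|)$. By (i), $\|[\cU,J]\|_\lambda\lesssim L\nu$. Duhamel's formula gives
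\[
\cU_\eta(t,s)-\cU(t,s)e^{(t-s)J}=\int_s^t\cU_\eta(t,t')\Big((\cA_\eta-\cA)\cU(t',s)+[J,\cU(t',s)]\Big)e^{(t'-s)J}\,dt' .
\]
We also have $\|e^{-(t-s)J}\cU e^{(t-s)J}-\cU\|_\lambda\lesssim\ell L\nu$. Since $\cW_\eta=\cU_0(s,t)e^{-(t-s)J}\cU_\eta$, we conclude that
\[
\|\cW_\eta-\cW\|_\lambda\lesssim\ell L(a+\nu).
\]

\smallskip
\emph{(iv) Conclusion.} Put $Y=(\cW-1)\chi_2(D)$. Write $B\chi_1(D)=\mathsf E\,b$, where $b$ is a scalar operator with $\|b\|\lesssim a$. By the frequency supports,
\[
[\cW,B]\Pi_\lambda=\big([Y,\mathsf E]\,b+\mathsf E\,[Y,b]\big)\Pi_\lambda-B[\cW,\chi_1]\Pi_\lambda .
\]
The first and the last terms are controlled by (ii) and (i). For $[Y,b]$ we use Lemma~\ref{lem:comm}, with
\[
\mathsf K=\{(y,\eta):|y|\le\ell L^2/\lambda,\ |\eta|\le L\}.
\]
We have $Y_\eta-Y=(\cW_\eta-\cW)\chi_2(D+\eta)+(\cW-1)(\chi_2(D+\eta)-\chi_2(D))$. So (iii), \eqref{eq:Wm1} and \eqref{eq:transl} give
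\[
\|[Y,e^{i\eta\cdot x}e^{iy\cdot D}]\|\lesssim\ell L^2(a+\nu),\qquad(y,\eta)\in\mathsf K .
\]

Next, $b$ is a superposition of the operators $\widehat{\p\psi}(t',\eta)\,e^{i\eta\cdot x}M_{t',\eta}(D)$, with $|\eta|\le L$. The multiplier $M_{t',\eta}$ is $e^{\pm i(t'-s)(|\xi|-|\xi+\eta|)}\chi_1(\xi)$ times symbols of order zero in $\xi$ and $\xi+\eta$. Therefore $|\nabla^jM_{t',\eta}|\lesssim(\ell L/\lambda)^j$, and
\[
|\check M_{t',\eta}(y)|\lesssim_j\lambda^3\jb{\lambda y/(\ell L)}^{-j}\qquad\text{for every }j .
\]
By (O1), $b=\int e^{i\eta\cdot x}e^{iy\cdot D}\,d\beta$ for a finite measure $\beta$, and $|\beta|(\mathsf K^c)\lesssim R^3(\ell L)^3L^{3-j}\lesssim R^{-10}$ for large $j$. Lemma~\ref{lem:comm} now gives $\|[Y,b]\|\lesssim a(a+\nu)\ell L^2$. This proves \eqref{eq:block}, and hence \eqref{eq:claim}.

\smallskip
{\bf Step 5: bisection.} For a diagonal term, put $\Delta_I=\mathcal B_I-B_I$. If $|I|\le1$, we apply \eqref{eq:claim} to the integrand, with $\ell=1$. This gives $\|\Delta_I\|\lesssim a(a+\nu)L^2\log R$.

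Otherwise, split $I=[s,t]$ at its midpoint $s'$ into $I_1$ and $I_2$. Then
\[
\Delta_I=\Delta_{I_1}+\cU(s,s')\Delta_{I_2}\cU(s',s)+\cW^{-1}[B,\cW],
\]
where $\cW=\cU_0(s,s')\cU(s',s)$ and $B=\cU_0(s,s')B_{I_2}\cU_0(s',s)$. We iterate until the intervals have length at most one. The conjugating propagators combine by the group law, so no constants accumulate. There are $O(\log R)$ generations, and the lengths in each generation add up to $|I|$. By \eqref{eq:claim},
\[
\|\Delta_I\|\lesssim a\ell_0L^2(\log R)^2(a+\nu)=R^{-\delta/4}(\log R)^2(a+\nu).
\]
Combining this with Step 3 and \eqref{eq:step2}, we get $\mu\lesssim a+o(1)\mu$. So $\mu\lesssim a$, and \eqref{eq:step1} gives \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem~\ref{thm:slab}}\label{sec:nonlinear}

Choose integers with
\[
N_0\ge60/\delta,\qquad N_1\ge10/\delta,\qquad N\ge N_1+n+30 .
\]
We work on the event where the following hold: Theorem~\ref{thm:iter} with $\eps=\delta/4$, for $u_1,\dots,u_{N_0}$ and a large fixed number of derivatives; Proposition~\ref{prop:dyson} for $i\le N_1$; and Proposition~\ref{prop:osc} for the finitely many functions $\psi$ used below. This event has overwhelming probability and does not depend on $f_*$.

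The difference $v=u-\ua$ solves
\begin{equation}\label{eq:v}
\Box v=\cN(\ua,v)+\cN(v,\ua)+\cN(v,v)+\mathcal E,\qquad
\mathcal E=f_*+\sum_{\substack{i,j\le N_0\\ i+j>N_0}}\cN(u_i,u_j).
\end{equation}
For $t\le0$ and $|\alpha|\le N$ we have $\|\p^\alpha\mathcal E(t)\|_{L^2}\le R^{-50}$. We make the bootstrap assumption
\begin{equation}\label{eq:boot}
\mathcal Y:=\sup_{t\le t_*}\big(\|v(t)\|_{H^{N+1}}+\|\p_tv(t)\|_{H^N}\big)\le R^{-20},
\end{equation}
where $-R<t_*\le0$. By local existence and the continuation criterion \cite[Section 6.4]{Ho}, it suffices to improve \eqref{eq:boot}.

The coefficient of $\p_t^2v$ in \eqref{eq:v} is a scalar of the form $-1+O(a)$. So we can solve for $\p_t^2v$, and by induction all spacetime derivatives of $v$ of order at most $N+1$ are $O(R^{-20})$ in $L^2(\R^3)$. Writing $H^s_*=H^s(\{t<t_*\})$, we get $\|v\|_{H^{N+1}_*}\lesssim R^{-19}$.

\smallskip
{\bf Step 1: the low norm.} Let $\tilde v=e^{-t/R}v$ and $\mathcal G=e^{-t/R}(\cN(v,v)+\mathcal E)$. For $t<t_*$ we have $\tilde v=\cK\tilde v+\Box_R^{-1}\mathcal G$, and hence
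\[
\tilde v=\cK^{N_1}\tilde v+\sum_{i<N_1}\cK^i\Box_R^{-1}\mathcal G .
\]
These operators are causal. So, after extending functions from the half space, their bounds on $\R^4$ apply to $H_*^s$. Proposition~\ref{prop:dyson} gives
\begin{equation}\label{eq:low}
\|v\|_{H^1_*}\lesssim R^4\kappa^{N_1}R^{-19}+R^6\big(R^{-38}+R^{-49}\big)\lesssim R^{-25}.
\end{equation}

\smallskip
{\bf Step 2: reduction to the model equation.} By Theorem~\ref{thm:iter}, the functions
\[
\p(\ua-g),\qquad R^{-1}\ua,\qquad\Box\ua,\qquad\p g\,\p g
\]
and their derivatives are small in the sense of Section~\ref{sec:top}. So the only linear terms on the right of \eqref{eq:v} whose coefficients are not small are those of the forms
\[
c\,Q(g,\p_\gamma v),\qquad c\,\p_\gamma g\,\Box v,\qquad c\,Q(\p^\alpha g,v)\quad(|\alpha|\le1).
\]
Here $Q$ is antisymmetric in the first form. We replace $c\,Q(\p^\alpha g,\cdot)$ by $Q(\psi,\cdot)$, where $\psi=P_{\le L}(c\,\p^\alpha g)$. The error has small coefficients. Indeed, a derivative of $c(X/R)$ gains $R^{-1}$, and the frequency tail is $O(R^{-100})$.

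Next we substitute $\p_t^2=\Delta-\Box$ on the right, and collect all multiples of $\Box v$ on the left. Their total coefficient is a scalar $1+O(a)$. Dividing by it changes the linear coefficients only by small functions, since $a^2\le a/\ell_0$.

Apply $\p_x^\alpha$ for $|\alpha|\le N$, and insert the cutoffs $\Pi$. We claim that the vector $(\p_x^\alpha v)_{|\alpha|\le N}$ solves an equation of the form \eqref{eq:model}. There are three kinds of terms to check.
\begin{itemize}
\item If at least one derivative falls on $\psi$ in $P_1$, we get a null term applied to $\cD_\gamma\p_x^\beta V$, with $|\beta|<N$. Since $T=\Sigma\sum_j(D_j/|D|)\p_j$, this is a null term applied to derivatives of $V$ of order at most $N$. The remaining linear terms are null or small terms for the same reason.
\item The second order part of the nonlinear terms is scalar, and its coefficients are small by \eqref{eq:boot}. We put it in $P_2$ when all $\p_x^\alpha$ fall on the second derivative. By the product estimates in $H^N$, all other nonlinear terms are $O(\mathcal Y^2)$ in $L^2$.
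\item The linear errors caused by inserting $\Pi$ have a bounded input or output frequency. They are $O(\|v(t)\|_{L^2}+\|\p v(t)\|_{L^2})$ in $H^N$.
\end{itemize}
This proves the claim, with
\[
\|\mathcal F(t)\|_{L^2}\lesssim\|v(t)\|_{L^2}+\|\p v(t)\|_{L^2}+R^{-40}.
\]

\smallskip
{\bf Step 3: closing the argument.} Proposition~\ref{prop:top} and \eqref{eq:low} give
\[
\sup_{t\le t_*}\|\p v(t)\|_{H^N}\lesssim R^{1/2}R^{-25}+R\cdot R^{-40}\lesssim R^{-24}.
\]
Integrating in time to recover $\|v\|_{L^2}$, we get $\mathcal Y\lesssim R^{-23}$. This improves \eqref{eq:boot}, so the solution exists up to $t=0$. The bounds in the theorem follow from Theorem~\ref{thm:iter} and Sobolev embedding. \qed

\begin{remark}\label{rmk:systems}
Replace the quasilinear term of \eqref{eq:main} by $\sum_{B,C}F^A_{BC}(d\phi^B,d^2\phi^C)$, with null forms satisfying $F^A_{BC}=F^C_{BA}$. Then Theorem~\ref{thm:main} still holds for $\delta>1/2$. Sections~\ref{sec:geom} and~\ref{sec:iterates}, and Step 1 above, do not use that the principal part is scalar. The inversion preserves the symmetry. For $\delta>1/2$, Theorem~\ref{thm:iter} with small $\eps$ shows that all coefficients in \eqref{eq:v} are $O(R^{-1})$. So the usual energy estimate for symmetric systems can replace Proposition~\ref{prop:top}.
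\end{remark}

\section{Proofs of the corollaries and of Theorem~\ref{thm:blow}}\label{sec:rest}

\subsection{Proof of Corollary~\ref{cor:pulses}}

For $Y\in h\mathbb Z^4$, let $e_Y$ be the function whose Fourier transform is $h^2e^{-ip\cdot Y}$ on $[-\pi/h,\pi/h]^4$ and zero elsewhere. These functions are real and orthonormal. So we may take $\gamma_Y=\int e_Y\,dW$.

Put $\Phi_X(Y)=\chi(Y/R)k(X-Y)$. Then
\[
f_h(X)-f(X)=\sigma\int\Big(h^2\sum_Y\Phi_X(Y)e_Y-\Phi_X\Big)\,dW .
\]
The functions $\Phi_X$ are uniformly smooth and have supports of bounded diameter. By Poisson summation, the integrand is $O(h^s)$ in $L^2$ for every $s$, and so are its $X$ derivatives. By (G2), w.o.p.\ $f_*=f_h-f$ satisfies the hypothesis of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref{cor:large}}

For $t\ge R$, the spatial Fourier transform of $(\p_t+i\Lambda)\phi_{\mathrm{lin}}$ is $-e^{it|\xi|}\hat f(|\xi|,\xi)$. Hence
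\[
\E\|\p\phi_{\mathrm{lin}}(R)\|_{L^2}^2=c\,\sigma^2R^4,\qquad c=(2\pi)^{-3}\|\chi\|_{L^2}^2\int|\hat k(|\xi|,\xi)|^2\,d\xi>0 .
\]
By the energy inequality, $\|\p\phi_{\mathrm{lin}}(R)\|_{L^2}$ is a Lipschitz function of the noise, with constant $O(\sigma R^{1/2})$. Gaussian concentration shows that it equals $(\sqrt c+o(1))R^{1-\delta}$ w.o.p. By \eqref{eq:decay}, $\|\p(\phi-\phi_{\mathrm{lin}})(R)\|_{L^2}\lesssim R^{1-3\delta/2}$. The other assertions are contained in Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:blow}}\label{sec:blow}

Choose a real $k_0\in C_c^\infty(\R^4)$ with $c_0=\|\p_tk_0\|_{L^2}^2-\|\nabla k_0\|_{L^2}^2>0$, and let $k=\Box k_0$. Choose $\chi$ supported in $|t|<1/10$, with $\chi(t,x)=\chi_0(t)\not\equiv0$ for $|x|\le1/2$. Then $f=\Box\Phi$, where
\[
\Phi(X)=\sigma\int\chi(Y/R)\,k_0(X-Y)\,dW(Y).
\]
All norms below are taken over $t\le R/5$. If a smooth solution $\phi$ exists there, then $y=e^{\Phi-\phi}$ is a positive solution of the linear problem
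\begin{equation}\label{eq:y}
\mathcal Ly:=\Box y-2m(d\Phi,dy)+m(d\Phi,d\Phi)\,y=0,\qquad y=1\ \text{ for }t\le-R .
\end{equation}
We show that, with probability tending to one, the solution of \eqref{eq:y} takes negative values.

\smallskip
{\bf Step 1: the averaged equation.} We have $\E\,m(d\Phi,d\Phi)=-c_0\sigma^2\chi(X/R)^2+O(R^{-3})$. Let $\bar y(X)=y_0(X/R)$, where
\[
\Box y_0=c_0\sigma_0^2\chi^2y_0,\qquad y_0=1\ \text{ for }t\le-1 .
\]
For $|x|\le1/10$ and $t\le1/5$, finite speed of propagation reduces this to $y_0''+c_0\sigma_0^2\chi_0^2y_0=0$. If $\sigma_0$ is large, Sturm's comparison theorem shows that $y_0$ changes sign. So $\bar y\le-c<0$ on a spacetime ball of radius $cR$ contained in $\{t\le R/5\}$.

\smallskip
{\bf Step 2: a corrector.} We have $\mathcal L\bar y=\Xi+O(R^{-3})$, where both terms are supported in $|X|\le R$ and
\[
\Xi=-2m(d\Phi,d\bar y)+\big(m(d\Phi,d\Phi)-\E\,m(d\Phi,d\Phi)\big)\bar y .
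\]
The field $\Xi$ is centered and has finite range of dependence. Its derivatives have variance $O(R^{-4})$.

Let $y_1$ be the retarded solution of $\Box y_1=-\Xi$. The fundamental solution gives mass $O(j^{-1})$ to each of the $O(j^2)$ unit cubes which meet the cone at distance about $j$. Therefore
\[
\E|y_1|^2+\E|\p y_1|^2\lesssim R^{-4}\sum_{j\lesssim R}1\lesssim R^{-3}.
\]
By Chebyshev's inequality and the Gaussian tail bound, with probability tending to one,
\[
\|y_1\|_{H^1}\le R^{0.6},\qquad\sup|\p\Phi|\lesssim\lambda:=R^{-1}\sqrt{\log R}.
\]
On this event,
\[
\mathcal L(\bar y+y_1)=-2m(d\Phi,dy_1)+m(d\Phi,d\Phi)y_1+O(R^{-3}),
\]
whose spacetime $L^2$ norm is $O(R^{-0.3})$.

\smallskip
{\bf Step 3: the remainder.} Let $z=y-\bar y-y_1$. The energy estimate gives
\[
\|\p z(t)\|_{L^2}+\lambda\|z(t)\|_{L^2}\lesssim e^{C\lambda R}R^{1/2}R^{-0.3}\lesssim R^{0.3}.
\]
So the spacetime $L^2$ norm of $y-\bar y$ is $O(R^{1.8})=o(R^2)$. Hence $y<0$ somewhere in the ball of Step 1. \qed

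\begin{remark}
The pulse in this example was chosen to make the proof short, and it emits no linear radiation. Adjoining a decoupled linear equation gives a system which blows up with radiated energy comparable to $R^2$.
\end{remark}

\appendix
\section{A commutator lemma}

For $z=(y,\eta)\in\R^6$, let $\pi_z=e^{i\eta\cdot x}e^{iy\cdot D}$, acting on vector valued functions in $L^2(\R^3)$. The following estimate is in the spirit of operator Lipschitz bounds \cite{Pe}. What matters for us is that it involves the operator norm of $b$, which can be far smaller than the total mass of $\beta$.

\begin{lemma}\label{lem:comm}
Let $b=\int\pi_z\,d\beta(z)$, where $\beta$ is a finite complex measure. Let $\mathsf K=\{|y|\le y_0,\ |\eta|\le\eta_0\}$, with $y_0,\eta_0>0$. For every bounded operator $Y$,
\[
\|[Y,b]\|\le C\|b\|\sup_{z\in\mathsf K}\|[Y,\pi_z]\|+2\|Y\|\,|\beta|(\mathsf K^c),
\]
where $C$ is absolute.
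\end{lemma}

\begin{proof}
The maps $\alpha_z(Y)=\pi_zY\pi_z^{-1}$ form an isometric action of $\R^6$. They satisfy $\alpha_\zeta(\pi_z)=e^{i\varsigma(\zeta,z)}\pi_z$, where $\varsigma$ is the symplectic form. Put $\omega=\sup_{z\in\mathsf K}\|\alpha_zY-Y\|$. This is the supremum in the statement.

We use coordinates in which $\mathsf K$ is a product of unit balls. Let $Y_0=\int\varphi(z)\,\alpha_zY\,dz$, where $\varphi\ge0$ is a fixed smooth bump of integral one supported in $\mathsf K$. Then $\|Y-Y_0\|\le\omega$, so $\|[Y-Y_0,b]\|\le2\omega\|b\|$.

Let $0\le\vartheta\le1$ be a fixed cutoff, equal to one on $\mathsf K$ and supported in $2\mathsf K$. Put
\[
\Phi(z)=\vartheta(z)(\alpha_zY_0-Y_0).
\]
We have $\|\Phi\|\le2\omega$. Every derivative of $\alpha_zY_0$ can be moved onto $\varphi$, and derivatives of $\varphi$ have integral zero. So all derivatives of $\Phi$ have norm $O(\omega)$. By Fourier inversion,
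\[
\Phi(z)=\int e^{i\varsigma(\zeta,z)}\Psi(\zeta)\,d\zeta,\qquad\int\|\Psi(\zeta)\|\,d\zeta\lesssim\omega .
\]
The last norm is unchanged by linear changes of coordinates. Finally,
\[
[b,Y_0]=\int(\alpha_zY_0-Y_0)\pi_z\,d\beta=\int\Psi(\zeta)\,\alpha_\zeta(b)\,d\zeta+\int(1-\vartheta)(\alpha_zY_0-Y_0)\pi_z\,d\beta .
\]
The first term is $O(\omega\|b\|)$, and the second is at most $2\|Y\||\beta|(\mathsf K^c)$.
\end{proof}

\end{document}
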